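\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\C}{{\bf C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cA}{{\cal A}}
\newcommand{\lto}{\rightsquigarrow}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Weak coupling limit of the one-dimensional Anderson model and a self-interacting telegraph process}
\author{Claude}
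\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the kinetic limit of the Anderson model on $\Z$, for i.i.d.\ potentials of finite variance and initial data that avoid the band edges and the band center. With coupling $\lambda\to0$ and space and time of order $\lambda^{-2}$, we prove:
(1) at every kinetic time the averaged Wigner function converges to the law of a classical particle which reverses its direction at a rate proportional to $1+2\ell$, where $\ell$ counts its earlier passages through its present position in its present direction;
(2) the convergence holds in probability if and only if the initial momentum does not concentrate on the scale $\lambda^2$.
This process takes the place of the linear Boltzmann equation in dimension one.
\end{abstract}

\section{Introduction}

In dimensions $d\ge2$, the motion of a quantum particle in a weak random potential is governed on the kinetic scale by the linear Boltzmann equation. Spohn \cite{S} proved this for $d\ge 3$ and short kinetic times, and Erd\H{o}s--Yau \cite{EY} for $d\ge2$ and all kinetic times. Chen \cite{C1,C2} treated the Anderson model on $\Z^3$ and showed that the limit is self-averaging, and Lukkarinen--Spohn \cite{LS} treated lattice waves. These proofs show that all interference terms are negligible. In $d=1$ they are not, and the Boltzmann equation does not apply.

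There are three lines of work on $d=1$. Berezinskii \cite{B} summed the leading diagrams for correlation functions at a given energy and obtained a hierarchy of equations. In the physics literature this method has given the long time density profile \cite{G,RW} and the first moments of the position \cite{NPF,PDC}. For acoustic pulses in randomly layered media, the same type of hierarchy was derived by diffusion approximation and represented by a jump Markov process in the depth variable \cite{AKPPW,FGPS}. In that theory statistical stability is explained by the decorrelation of distinct frequencies. In spectral theory, Kritchevski--Valk\'o--Vir\'ag \cite{KVV} found the diffusion limit of the transfer matrices on the scale $\lambda^{-2}$. Nakano \cite{N} treated a continuum model and noted that distinct energies decouple. Recently Dumaz--Labb\'e \cite{DL} constructed the corresponding white noise Dirac operator on the line, and announced that it is the small disorder limit of one-dimensional Schr\"odinger operators near a fixed energy.

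As far as we know, the one-dimensional counterpart of the theorem of Erd\H{o}s--Yau has not been established. In this paper
(1) we prove that the averaged Wigner function converges for general initial data, and identify the limit as the law of a classical motion with memory;
(2) we give a necessary and sufficient condition for self-averaging.

\subsection{Background and setting}

We consider on $\ell^2(\Z)$
\[
(H\psi)(n):=-\psi(n+1)-\psi(n-1)+\lambda V_n\psi(n),
\]
where the $V_n$ are real i.i.d.\ random variables with $\E V_n=0$ and $\E V_n^2=1$. Set $\e:=\lambda^2$. The mean free path and the localization length are both of order $\e^{-1}$, so that localization must already be visible in the kinetic limit.

Let $\T=\R/2\pi\Z$ and $\hat\psi(k)=(2\pi)^{-1/2}\sum_ne^{-ikn}\psi(n)$. We write $b(p)$ for the Fourier multiplier with symbol $b$, and $x_\e$ for multiplication by $\e n$. The free operator is $H_0=e(p)$, and
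\[
e(k):=-2\cos k,\qquad v(k):=e'(k)=2\sin k .
\]
Let $\psi^\e$ be deterministic unit vectors and $\psi^\e_t:=e^{-itH/\e}\psi^\e$. We test the Wigner function against $a\in C_c(\R)$ and $b\in C(\T)$:
\[
W^\e_t(a,b):=\langle\psi^\e_t,\,a(x_\e)b(p)\,\psi^\e_t\rangle .
\]
Let $\Sigma:=\{0,\pm\pi/2,\pi\}$. We assume the following throughout.

\medskip\noindent
{\bf (A)} There is a probability measure $\mu_0$ on $\R\times\T$ with $\mu_0(\R\times\Sigma)=0$ such that $W_0^\e(a,b)\to\int a(x)b(k)\,d\mu_0$ for all $a,b$ as $\e\to0$.

\subsection{Results for the averaged Wigner function}

We define a process $(X_t,S_t)\in\R\times\{\pm1\}$ by $X_0=0$, $S_0=+1$, $dX_t=S_t\,dt$, and the following rule. Let
\[
\ell^\tau_t(x):=\sharp\{u<t\;|\;X_u=x,\ S_u=\tau\},\qquad \tau=\pm1 .
\]
Given the past, $S$ changes sign at time $t$ with intensity
\begin{equation}\label{rate}
1+2\,\ell_t^{S_t}(X_t).
\end{equation}
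After $m$ reversals the intensity is at most $1+2m$, so this defines the process up to the accumulation time $\zeta$ of the reversals. We shall see that $\zeta=\infty$ a.s. We call $(X,S)$ the \emph{self-interacting telegraph process}.

\begin{theorem}\label{mean}
Assume {\rm(A)}. For all $t\ge0$, $a\in C_c(\R)$ and $b\in C(\T)$,
\begin{equation}\label{limit}
\lim_{\e\to0}\E\,W^\e_t(a,b)=\int\E\Big[a\big(x+v|v|X_{t/|v|}\big)\,b\big(S_{t/|v|}\,k\big)\Big]\,d\mu_0(x,k),
\end{equation}
where $v=v(k)$.
\end{theorem}

If (\ref{rate}) is replaced by the constant $1$, the right side of (\ref{limit}) becomes the solution of the linear Boltzmann equation
\[
\partial_t\mu+v(k)\partial_x\mu=|v(k)|^{-1}\big(\mu(x,-k)-\mu(x,k)\big).
\]
Thus the whole effect of interference is the term $2\ell$.

\begin{remark}
The excluded momenta are the band edges, where $v=0$, and the band center, where the backscattering noise degenerates \cite{KW}. We do not treat data that concentrate there.
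\end{remark}

\subsection{Results for a single sample}

Without the expectation we need one more condition.

\medskip\noindent
{\bf (B)} $\displaystyle\lim_{\e\to0}\ \sup_{k}\int_k^{k+\e}|\hat\psi^\e(q)|^2dq=0$.

\begin{theorem}\label{sample}
Assume {\rm(A)} and fix $t>0$. Then $W_t^\e(a,b)$ converges in probability to the right side of {\rm(\ref{limit})} for all $a,b$ if and only if {\rm(B)} holds.
\end{theorem}

\begin{remark}
(B) holds whenever the momentum marginal of $\mu_0$ has no atoms. In particular both theorems apply to any fixed $\psi\in\ell^2(\Z)$, such as $\delta_0$. For $h\in C_c^\infty(\R)$ and $k\notin\Sigma$, (B) also holds for the normalized packets proportional to $h(\sqrt\e\,n)e^{ikn}$. It fails for those proportional to $h(\e n)e^{ikn}$.
\end{remark}

\subsection{Results for the limit process}

The Boltzmann process has $\E S_t=e^{-2t}$ and is diffusive. The process (\ref{rate}) differs from it at both short and long times.

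\begin{theorem}\label{process}
{\rm(1)} $\E S_t=e^{-2t}-t^3/6+O(t^4)$ as $t\to0$.\\
{\rm(2)} For every $T\ge1$,
\[
\frac1T\int_0^\infty e^{-t/T}\,\PP(X_t\in dx)\,dt\le 3\,e^{-|x|/4}\,dx .
\]
\end{theorem}

\begin{remark}
By (1), $\E S_t$ is not an exponential. Hence the maps from $\mu_0$ to the limit at time $t$ do not form a semigroup. Integrating (1) gives $\E X_t=t-t^2+\frac23t^3-\frac38t^4+O(t^5)$. This agrees with the expansion obtained from Berezinskii's diagrams in \cite{PDC}, with mean free path and time equal to $1/2$.
\end{remark}

The proof has three parts. First, the diffusion limit of the Pr\"ufer variables shows that a packet of momentum width $\e$ evolves by a white noise Dirac operator. For one fixed energy this is the convergence announced in \cite{DL}. We need moving energies and pairs of energies, so we give a proof. Second, the mean square of the Green function of this operator solves Berezinskii's equations. We show that the same equations describe the crossing numbers of (\ref{rate}); this is a Ray--Knight argument in the spirit of T\'oth \cite{T}. Third, translation invariance lets us pass from narrow packets to general data, which may be superpositions of $\e^{-1}$ such packets.

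Section 2 contains the first part. Theorems \ref{mean}, \ref{sample} and \ref{process} are proved in Sections 3, 4 and 5. The Appendix collects the standard facts that we use and a combinatorial lemma. The value of a constant $C$ may differ at each occurrence.

\section{Preparation}

\subsection{Dirac operators}

Let $\cH:=L^2(\R;\C^2)$, with components $f=(f_+,f_-)$, let $\sigma:=\diag(1,-1)$, and fix $v>0$. We describe Dirac operators by paths in a group, as in \cite{VV,DL}. For a continuous $\Phi:\R\to SU(1,1)$, so that $\Phi^*\sigma\Phi=\sigma$, set
\[
D_\Phi(\Phi g):=-iv\,\sigma\Phi g',\qquad g\in C^1_c(\R;\C^2).
\]
For $z\in\C$ we call $u=\Phi q$ a \emph{$z$-solution} if $-iv\sigma\Phi q'=zu$. Since $u^*\sigma u=q^*\sigma q$, a $z$-solution satisfies
\begin{equation}\label{flux}
(u^*\sigma u)'=-\frac{2\,{\rm Im}\,z}{v}\,|u|^2 .
\end{equation}

\begin{lemma}\label{sa}
$D_\Phi$ is essentially self-adjoint. If $\Phi_j\to\Phi$ locally uniformly, then $e^{-itD_{\Phi_j}}\to e^{-itD_\Phi}$ strongly.
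\end{lemma}

\begin{proof}
$D_\Phi$ is symmetric because $\langle\Phi h,D_\Phi\Phi g\rangle=-iv\int h^*\sigma g'$. The same computation shows that $D_\Phi^*(\Phi q)=w$ means $-iv\sigma\Phi q'=w$, for $\Phi q,w\in\cH$. So an element $u$ of $\ker(D_\Phi^*\mp i)$ is a $(\pm i)$-solution. By (\ref{flux}) the integrable function $u^*\sigma u$ is monotone. Hence it vanishes, and $u=0$.

For the second claim, $\Phi_jg\to\Phi g$ and $D_{\Phi_j}\Phi_jg\to D_\Phi\Phi g$. This gives strong resolvent convergence.
\end{proof}

Let $B$ and $Z$ be independent two-sided Brownian motions, with $B$ real, $Z$ complex, and $\E B_1^2=\E|Z_1|^2=1$. Let $\Phi$ solve, on both sides of $0$, the Stratonovich equation
\begin{equation}\label{SDE}
d\Phi=-\frac iv\,\sigma\circ d\cN\,\Phi,\qquad \Phi(0)=1,\qquad
\cN:=\begin{pmatrix}B&Z\\ \bar Z&B\end{pmatrix}.
\end{equation}
We denote the closure of $D_\Phi$ by $D$. Formally $D=-iv\sigma\partial_x+\cN'$. Its $z$-solutions satisfy
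\begin{equation}\label{zsol}
du=\frac iv\,\sigma\,(z\,dx-\circ\, d\cN)\,u .
\end{equation}
We write $D^Y$ for the operator obtained by replacing $(B,Z)$ with $(0,Y)$, where $Y$ is a complex Brownian motion. The following symmetries are also observed in \cite{DL}.

\begin{lemma}\label{sym}
{\rm(1)} $e^{i\sigma B/v}De^{-i\sigma B/v}=D^Y$, where $dY=e^{2iB/v}dZ$. The process $Y$ is a complex Brownian motion independent of $B$.\\
{\rm(2)} For $\alpha,\beta\in\R$, we have $e^{i\sigma(\alpha x+\beta)}D^Ye^{-i\sigma(\alpha x+\beta)}=D^{\tilde Y}-v\alpha$, where $d\tilde Y=e^{2i(\alpha x+\beta)}dY$. The process $\tilde Y$ has the same law as $Y$.\\
{\rm(3)} The law of $D^Y$ is invariant under translations and under the reflection $f\mapsto(f_-(-x),f_+(-x))$. If length is measured in units of $v^2$, then $D^Y$ has the law of $v^{-1}$ times the operator with $v=1$.
\end{lemma}

\begin{proof}
For a real continuous $\varphi$ we have $e^{i\sigma\varphi}D_\Phi e^{-i\sigma\varphi}=D_{e^{i\sigma\varphi}\Phi}$. Multiplying $\Phi$ on the right by a constant matrix does not change $D_\Phi$. Now (1) follows from the chain rule.

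In (2), the chain rule and (\ref{zsol}) show that the columns of $\Psi:=e^{i\sigma(\alpha x+\beta)}\Phi$ are $v\alpha$-solutions for $D^{\tilde Y}$. Hence $D^{\tilde Y}(\Psi g)=v\alpha\Psi g-iv\sigma\Psi g'$, which is the claim. Part (3) follows from the corresponding invariances of Brownian motion.
\end{proof}

\subsection{Pr\"ufer variables}

In the rest of this section $\e\to0$ along a sequence, and $k=k_\e\to k_*\in(0,\pi)\setminus\{\pi/2\}$. We call such a sequence $(\e,k)$ \emph{admissible}. The operator $D$ is taken with $v=v(k_*)$.

Define the row vector $w_n:=(e^{ikn},e^{-ikn})$ and the matrices
\[
\Phi^\e_0:=1,\qquad \Phi^\e_{n+1}=\Big(1-\frac{i\lambda V_n}{v(k)}\,\sigma w_n^*w_n\Big)\Phi^\e_n,\qquad n\in\Z .
\]
Since $w_n\sigma w_n^*=0$, the inverse of the bracket is obtained by changing the sign of $V_n$, and $w_n\Phi^\e_{n+1}=w_n\Phi^\e_n$. We also have $w_{n+1}\sigma w_n^*=iv(k)$. It follows that $u_n:=w_n\Phi_n^\e$ satisfies
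\[
u_{n-1}=w_{n-1}\Phi^\e_n,\qquad u_{n+1}=w_{n+1}\Phi^\e_n+\lambda V_nu_n .
\]
Thus both entries of $u$ solve $Hu=e(k)u$, and $\Phi^\e$ is their complex Pr\"ufer amplitude. For $k,k'\in\T$ set
\[
d(k,k'):=\min\{\dist(k+k',\pi\Z),\ \dist(k-k',\pi\Z)\}.
\]

\begin{lemma}\label{prufer}
The process $x\mapsto\Phi^\e_{\lfloor x/\e\rfloor}$ converges in law, locally uniformly, to the solution of {\rm(\ref{SDE})}. Suppose that $(\e,k')$ is also admissible and $d(k,k')/\e\to\infty$. Then the two processes converge jointly. The limits are driven by $(B,Z)$ and $(B,Z')$, where $B,Z,Z'$ are independent.
\end{lemma}

\begin{proof}
Each frequency $\alpha\in\{2k,4k,2k',4k',2k\pm2k'\}$ satisfies $\dist(\alpha,2\pi\Z)/\e\to\infty$. Hence $\e\sum_{0\le n<x/\e}e^{i\alpha n}\to0$. By Lindeberg's invariance principle,
\[
\lambda\sum_{0\le n<x/\e}V_n\,\big(1,\,e^{-2ikn},\,e^{-2ik'n}\big)\ \longrightarrow\ (B_x,Z_x,Z'_x)
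\]
in law. By (F1) in the Appendix, $\Phi^\e$ converges to the solution of the It\^o version of (\ref{SDE}), jointly for $k$ and $k'$. This is the same equation as (\ref{SDE}), because $(\sigma\,d\cN)^2=dB^2-dZ\,d\bar Z=0$. The negative half-line is independent and is treated in the same way.
\end{proof}

The potential can be recovered from $\Phi^\e$. By Skorokhod's theorem we may therefore assume that the convergence in Lemma \ref{prufer} is almost sure, whenever we prove a statement about laws.

\subsection{Wave packets}

Define an isometry $I=I_{\e,k}:\ell^2(\Z)\to\cH$ by
\[
\widehat{(I\psi)_\pm}(q):=\sqrt\e\,\hat\psi(\pm k+\e q)\,1\{0<k\pm\e q<\pi\}.
\]
We write $\psi_\e\lto f$ if $I\psi_\e\to f$ in $\cH$. For example $I^*f\lto f$. For uniformly bounded operators we write $O_\e\lto O$ if $\psi_\e\lto f$ implies $O_\e\psi_\e\lto Of$. This relation is preserved by sums and products.

If $f$ is a Schwartz function and $\hat f$ has compact support, then $(I^*f)(n)=\sqrt\e\,w_nf(\e n)$ for small $\e$. Such $f$ are dense. It follows that, for $f_\e:\Z\to\C^2$,
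\begin{equation}\label{step}
f_\e(\lfloor\cdot/\e\rfloor)\to f\ \mbox{ in }\cH\quad\Longrightarrow\quad \sqrt\e\,w_nf_\e(n)\lto f .
\end{equation}
In particular $e^{i\theta x_\e}\lto e^{i\theta x}$. Also $b(p)\lto\diag(b(k_*),b(-k_*))$ if $b$ is bounded, and continuous at $\pm k_*$.

For $\theta\in\R$ and $b\in C(\T)$ set
\[
A_\e(t):=e^{itH/\e}\,e^{i\theta x_\e}b(p)\,e^{-itH/\e},\qquad
\cA(t):=e^{itD}\,e^{i\theta x}\diag(b(k_*),b(-k_*))\,e^{-itD}.
\]

\begin{proposition}\label{packet}
If the convergence in Lemma \ref{prufer} is almost sure, then almost surely $A_\e(t)\lto\cA(t)$ and $A_\e(t)^*\lto\cA(t)^*$.
\end{proposition}

\begin{proof}
Let $h_\e:=(H-e(k))/\e$. It suffices to show $e^{-ith_\e}\lto e^{-itD}$ for all real $t$.

For $g\in C_c^1(\R;\C^2)$ set $\psi_\e(n):=\sqrt\e\,u_ng(\e n)$. Then $\psi_\e\lto\Phi g$ by (\ref{step}). Since $Hu=e(k)u$,
\[
(h_\e\psi_\e)(n)=-\sqrt\e\sum_\pm u_{n\pm1}\,\frac{g(\e n\pm\e)-g(\e n)}{\e}.
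\]
We have $u_{n\pm1}=w_{n\pm1}\Phi(\e n)+o(1)$ uniformly for bounded $\e n$, and $w_{n+1}-w_{n-1}=iv(k)w_n\sigma$. Hence (\ref{step}) gives
\[
h_\e\psi_\e\lto-iv\sigma\Phi g'=D\Phi g .
\]
The vectors $(D\pm i)\Phi g$ are dense by Lemma \ref{sa}, so $(h_\e\pm i)^{-1}\lto(D\pm i)^{-1}$. By the Stone--Weierstrass theorem, $\chi(h_\e)\lto\chi(D)$ for all $\chi\in C_0(\R)$.

Finally, given $f$, choose $\chi\in C_c(\R)$ such that $\|(1-\chi(D))f\|$ is small. Then $\limsup\|(1-\chi(h_\e))I^*f\|$ is small as well. Applying the last convergence to $e^{-it\,\cdot}\chi$ completes the proof.
\end{proof}

\section{The averaged Wigner function}

\subsection{Behavior of the crossing numbers}

For $j=0,1$ let $N^{(j)}$ be the birth and death chain on $\{0,1,2,\dots\}$ with generator
\[
(\cL_jf)_n:=(n+j)^2(f_{n+1}-f_n)+n^2(f_{n-1}-f_n).
\]
These chains do not explode; see (F4). Fix $s>0$ and define
\begin{align*}
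r_n&:=\E_n\exp\Big(-2s\int_0^\infty N^{(0)}_u\,du\Big),\qquad r'_n:=r_{n+1},\\
(P_xf)_n&:=\E_n\Big[\exp\Big(-s\int_0^x(2N_u^{(1)}+1)\,du\Big)\,f_{N^{(1)}_x}\Big].
\end{align*}
With $(f,g):=\sum_{n\ge0}f_ng_n$, we set for $x>0$
\begin{equation}\label{rho}
\begin{aligned}
\varrho_+(x)&:=(r,P_xr),&\qquad \varrho_-(x)&:=(r,P_xr'),\\
\varrho_+(-x)&:=(r',P_xr'),& \varrho_-(-x)&:=(r',P_xr).
\end{aligned}
\end{equation}
This is a probabilistic form of Berezinskii's solution \cite{B}; compare \cite{FGPS}. The next proposition connects it with (\ref{rate}).

\begin{proposition}\label{RK}
For $\tau=\pm$,
\[
\int_0^\infty e^{-st}\,\PP(t<\zeta,\ X_t\in dx,\ S_t=\tau)\,dt=\varrho_\tau(x)\,dx .
\]
\end{proposition}

\begin{proof}
Consider a path of duration $t$ which reverses at the times $t_1<\dots<t_m$ and ends at $x$ in direction $\tau$. Let $z_i:=X_{t_i}$ be its turning points. The map $(t_1,\dots,t_m,t)\mapsto(z_1,\dots,z_m,x)$ has Jacobian $\pm1$. We may assume that $0,x,z_1,\dots,z_m$ are distinct.

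The \emph{type} of a turning point is the direction in which the particle moves just before it turns there. The crossing numbers $\ell^\pm:=\ell_t^\pm$ are compactly supported step functions with values in $\{0,1,2,\dots\}$. They have the following jumps and no others.
\begin{itemize}
\item[(i)] Across a turning point of type $\kappa$, read in direction $\kappa$, both $\ell^+$ and $\ell^-$ drop by one.
\item[(ii)] Across $0$, read to the right, $\ell^+$ rises by one.
\item[(iii)] Across $x$, read in direction $\tau$, $\ell^\tau$ drops by one.
\end{itemize}
We call any pair of such step functions satisfying (i)--(iii) a \emph{profile}. For a turning point $z$ of type $\kappa$, let $c(z)$ be the value of $\ell^\kappa$ next to $z$ on the side facing $x$.

Suppose that the path turns at $z$ on its $j(z)$-th arrival there in direction $\kappa$. The intensity (\ref{rate}) just before this reversal is $2j(z)-1$. The $j$-th passage through a point in a given direction has intensity $2j-1$, and $\sum_{j\le \ell}(2j-1)=\ell^2$. So the integral of the intensity along the path is $\int((\ell^+)^2+(\ell^-)^2)\,dy$. Moreover $t=\int(\ell^++\ell^-)\,dy$. The density of the path, multiplied by $e^{-st}$, is therefore
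\[
\prod_z(2j(z)-1)\cdot e^{-{\cal E}},\qquad
{\cal E}:=\int\big((\ell^+)^2+(\ell^-)^2+s(\ell^++\ell^-)\big)\,dy .
\]
By Lemma \ref{lastexit}, the paths with a given profile correspond bijectively to the choices $1\le j(z)\le c(z)$. Summing over these paths, we find that the profile has weight
\begin{equation}\label{weight}
\prod_zc(z)^2\cdot e^{-{\cal E}}.
\end{equation}

It remains to integrate (\ref{weight}) over all profiles. Let $J$ be the interval between $0$ and $x$.

On each component of the complement of $J$ we have $\ell^+=\ell^-=:n$. Read the profile away from $J$. At every jump, $c(z)$ is the value of $n$ before the jump, and the integrand of ${\cal E}$ is $2n^2+2sn$. So the weight is the path density of $N^{(0)}$ times $\exp(-2s\int N^{(0)})$. Its integral is $r_n$, where $n$ is the value at the end of $J$. Here we use that paths of $N^{(0)}$ which are never absorbed at $0$ do not contribute to $r_n$.

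On $J$ the two crossing numbers are $n$ and $n+1$. Read the profile from $0$ to $x$. Then $c(z)=n+1$ at a jump $n\to n+1$, and $c(z)=n$ at a jump $n\to n-1$. The integrand of ${\cal E}$ is $n^2+(n+1)^2+s(2n+1)$. The integral over this part is therefore the kernel of $P_{|x|}$.

Finally we match the pieces. By (ii), the outer value at $0$ is $n$ if $x>0$, and $n+1$ if $x<0$. By (iii), the outer value at $x$ is $n$ if $\tau x>0$, and $n+1$ otherwise. This gives (\ref{rho}).
\end{proof}

\subsection{Behavior of the Green function}

In this subsection $v=1$, except in Proposition \ref{dirac}, and $z=is/2$. Let $u$ and $\tilde u$ be the $z$-solutions for $D^Y$ which are square integrable at $+\infty$ and at $-\infty$ respectively; see (F5). Set
\[
R:=\frac{u_-}{u_+},\qquad \tilde R:=\frac{\tilde u_+}{\tilde u_-},\qquad |R|,\,|\tilde R|<1 .
\]
For $f=(f_+,0)$ bounded with compact support, $(D^Y-z)^{-1}f=\int G(\cdot,y)f_+(y)\,dy$. Here $G(\cdot,y)$ is the square integrable function which is a $z$-solution on both sides of $y$ and jumps by $(i,0)$ at $y$. Explicitly,
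\begin{equation}\label{green}
G(x,y)=\frac{i}{1-R(y)\tilde R(y)}\times
\begin{cases}u(x)/u_+(y)&(x>y),\\ R(y)\,\tilde u(x)/\tilde u_-(y)&(x<y).\end{cases}
\end{equation}

\begin{lemma}\label{G2}
$\E|G_\tau(x,y)|^2=\varrho_\tau(x-y)$ for $\tau=\pm$ and $x\ne y$.
\end{lemma}

\begin{proof}
Fix $x$ and let $y=x-\xi$ with $\xi\ge0$. Put $R=R(y)$ and $T:=u_+(x)/u_+(y)$. As processes in $\xi$, they are adapted to the increments of $Y$ to the right of $y$. Let $\check Y_\xi:=Y_x-Y_{x-\xi}$. By (\ref{zsol}) and (F2),
\[
dR=-sR\,d\xi-i\,d\overline{\check Y}-iR^2\circ d\check Y,\qquad
dT=-\frac s2\,T\,d\xi-iRT\circ d\check Y .
\]
For $j=0,1$ set $U_n:=R^nT^j$. In It\^o form,
\[
dU_n=-\frac12\big(s(2n+j)+n^2+(n+j)^2\big)U_n\,d\xi-in\,U_{n-1}\,d\overline{\check Y}-i(n+j)\,U_{n+1}\,d\check Y .
\]
Since $|R|<1$, all moments of $T$ are locally bounded in $\xi$, and $|U_n|\le|U_0|$. Hence $m_n:=\E|U_n|^2$ is bounded in $n$, locally uniformly in $\xi$, and solves
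\begin{equation}\label{ber}
\partial_\xi m_n=(\cL_jm)_n-s(2n+j)\,m_n .
\end{equation}
The same holds for $\E[|U_n|^2|R(x)|^2]$.

For $j=0$, $m$ does not depend on $\xi$ by translation invariance, and $m_0=1$. Letting $\xi\to\infty$ in (F4) gives $\E|R|^{2n}=r_n$. For $j=1$, (F4) then gives
\[
\E|R^nT|^2=(P_\xi r)_n,\qquad \E\big[|R^nT|^2|R(x)|^2\big]=(P_\xi r')_n .
\]
By reflection, the same formulas hold for the corresponding quantities built from $\tilde u$.

In (\ref{green}), the quantities built from $u$ and from $\tilde u$ depend on increments of $Y$ on opposite sides of $y$, so they are independent. By Lemma \ref{sym}(2) with $\alpha=0$, the laws of $R(y)$ and $\tilde R(y)$ are rotation invariant. We average over the phase of $\tilde R(y)$ if $x>y$, and over that of $R(y)$ if $x<y$. This replaces $|1-R\tilde R|^{-2}$ by $\sum_n|R|^{2n}|\tilde R|^{2n}$, and we obtain the four formulas (\ref{rho}).
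\end{proof}

\begin{proposition}\label{dirac}
We have $\zeta=\infty$ a.s. Let $v>0$ and let $A=\diag(a_+(x),a_-(x))$ with $a_\pm$ bounded and continuous. Then for $t\ge 0$
\[
\E\big[e^{itD}Ae^{-itD}\,\big|\,B\big]=\diag(M_+,M_-),
\]
where $M_\pm$ is multiplication by the deterministic function
\[
M_\pm(y):=\E\big[a_{\pm S_{t/v}}(y\pm v^2X_{t/v})\big].
\]
\end{proposition}

\begin{proof}
Diagonal multiplication operators commute with $e^{i\sigma B/v}$. By Lemma \ref{sym}(1),(3) it therefore suffices to compute $O_t:=\E[e^{itD^Y}Ae^{-itD^Y}]$ for $v=1$. By linearity we may take $A\ge0$. By Lemma \ref{sym}(2), $O_t$ commutes with $e^{i\sigma\beta}$, so it does not mix the two components. By reflection it is enough to consider $f=(f_+,0)$, which we take bounded with compact support.

Parseval's formula gives
\[
\int_0^\infty e^{-st}\langle f,O_tf\rangle\,dt=\int\frac{d\omega}{2\pi}\,\E\,\big\|A^{1/2}(D^Y-\omega-z)^{-1}f\big\|^2 .
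\]
By Lemma \ref{sym}(2) with $\alpha=-\omega$, the expectation on the right equals
\[
\E\sum_\tau\int a_\tau(x)\,\Big|\int G_\tau(x,y)e^{-i\omega y}f_+(y)\,dy\Big|^2dx .
\]
We integrate over $\omega$ by Plancherel's theorem and apply Lemma \ref{G2}:
\begin{equation}\label{laplace}
\int_0^\infty e^{-st}\langle f,O_tf\rangle\,dt=\sum_\tau\iint a_\tau(x)\,\varrho_\tau(x-y)\,|f_+(y)|^2\,dx\,dy .
\end{equation}
For $A=1$ this says $\int(\varrho_++\varrho_-)=1/s$. By Proposition \ref{RK}, $\E e^{-s\zeta}=0$, so $\zeta=\infty$ a.s.

For general $A$, (\ref{laplace}) and Proposition \ref{RK} show that $\langle f,O_tf\rangle$ and $\int M_+|f_+|^2$ have the same Laplace transform in $t$. Both are bounded. Both are continuous, since a fixed time is a.s.\ not a reversal time. Hence they are equal.
\end{proof}

\subsection{Proof of Theorem \ref{mean}}

We call a bounded family $\psi^\e\in\ell^2(\Z)$ \emph{tame} if for every $\delta>0$ there are a compact set $\Gamma\subset\T\setminus\Sigma$, a number $L$, and vectors $\phi^\e$ such that, for small $\e$,
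\begin{equation}\label{tame}
\|\psi^\e-\phi^\e\|\le\delta,\qquad \supp\hat\phi^\e\subset\Gamma,\qquad \|x_\e\phi^\e\|\le L .
\end{equation}
Tameness is preserved by linear combinations and by $\chi(p)$ with $\chi\in C(\T)$. Along an admissible sequence, $I^*f$ is tame for every $f\in\cH$.

Since $\mu_0$ has total mass one, (A) implies $\limsup_\e\|1_{|x_\e|>L}\psi^\e\|\to0$ as $L\to\infty$. So the convergence in (A) extends to bounded continuous $a$. Moreover the initial data are tame: take $\phi^\e=\chi(p)1_{|x_\e|\le L'}\psi^\e$, with $L'$ large and $\chi$ a smooth cutoff vanishing near $\Sigma$.

The next lemma reduces estimates for tame families to estimates for narrow packets.

\begin{lemma}\label{transfer}
Let $\e\to0$ along a sequence. Let $O_\e$ be uniformly bounded random operators such that $\E[O_\e^*O_\e]$ commutes with translations. Suppose that $\E\|O_\e I_{\e,k}^*f\|^2\to0$ for every $f\in\cH$ and every admissible $(\e,k)$ taken along a subsequence. Then $\E\|O_\e\psi^\e\|^2\to0$ for every tame family $\psi^\e$.
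\end{lemma}

\begin{proof}
We have $\E[O_\e^*O_\e]=\gamma_\e(p)$ for a bounded function $\gamma_\e\ge0$. It suffices to treat $\phi^\e$ as in (\ref{tame}). Take $\hat f=(1_{[0,1]},0)$ and $\hat f=(0,1_{[0,1]})$ in the hypothesis. By compactness of $\Gamma$,
\[
\eta_\e:=\sup_J\frac1\e\int_J\gamma_\e\,dk\to0,
\]
where $J$ runs over the intervals of length $\e$ that meet $\Gamma$. On such an interval,
\[
\e\sup_J|\hat\phi^\e|^2\le\int_J\big(2|\hat\phi^\e|^2+\e^2|\partial_k\hat\phi^\e|^2\big)\,dk .
\]
Covering $\Gamma$ by disjoint intervals of this kind, we obtain
\[
\E\|O_\e\phi^\e\|^2=\int\gamma_\e|\hat\phi^\e|^2dk\le\eta_\e\big(2\|\phi^\e\|^2+L^2\big)\to0 .\qedhere
\]
\end{proof}

Conjugating $A_\e(t)$ by the unit translation shifts the potential and multiplies the operator by a phase $e^{\pm i\theta\e}$. This remains true if we multiply $A_\e(t)$ on either side by Fourier multipliers, or subtract an operator $e^{i\theta x_\e}m(p)$. For all operators $O_\e$ used below, $\E[O_\e^*O_\e]$ therefore commutes with translations.

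\begin{proof}[Proof of Theorem \ref{mean}]
For $k\notin\Sigma$ and $v=v(k)$, let
\[
m(k):=\E\big[e^{i\theta v|v|X_{t/|v|}}\,b(S_{t/|v|}k)\big].
\]
This function is bounded, and continuous outside $\Sigma$. Set $O_\e:=\E A_\e(t)-e^{i\theta x_\e}m(p)$. Along an admissible sequence, Proposition \ref{packet}, dominated convergence and Proposition \ref{dirac} give
\[
\E A_\e(t)\lto\E\cA(t)=e^{i\theta x}\diag(m(k_*),m(-k_*)).
\]
Thus $O_\e\lto0$, and $\|O_\e\psi^\e\|\to0$ by Lemma \ref{transfer}.

Next, (A) gives $\langle\psi^\e,e^{i\theta x_\e}m(p)\psi^\e\rangle\to\int e^{i\theta x}m(k)\,d\mu_0$. Indeed $m$ may be cut off near $\Sigma$ with a small error on both sides. This proves (\ref{limit}) for $a=e^{i\theta x}$. Integration over $\theta$ gives the result for $a\in C_c^\infty(\R)$, and uniform approximation gives it for $a\in C_c(\R)$.
\end{proof}

\section{Self-averaging}

Fix $t,\theta,b$, and set $F_\e(\psi):=\langle\psi,A_\e(t)\psi\rangle$. Covariances of complex random variables are taken in the Hermitian sense.

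\subsection{Decorrelation of energies}

For two families $\psi^\e,\phi^\e$ let
\[
\Delta(\psi,\phi):=\lim_{K\to\infty}\limsup_{\e\to0}\iint_{d(k,k')\le K\e}|\hat\psi^\e(k)|^2|\hat\phi^\e(k')|^2\,dk\,dk' .
\]

\begin{proposition}\label{cov}
If $\psi^\e$ and $\phi^\e$ are tame, then
\[
\limsup_{\e\to0}\big|\Cov(F_\e(\psi^\e),F_\e(\phi^\e))\big|\le\|b\|_\infty^2\,\Delta(\psi,\phi).
\]
\end{proposition}

\begin{proof}
Both sides change by $O(\delta)$ if the vectors change by $\delta$ in norm. So we may assume that both families satisfy the last two conditions in (\ref{tame}).

\medskip\noindent
\emph{Step 1: decomposition into energy windows.}
Take a real $h\in C_c^\infty((-1,1))$ with $\int h^2=1$. For $K\ge1$ set
\[
\psi_E:=h\Big(\frac{H_0-E}{K\e}\Big)\psi^\e,\qquad d\nu(E):=\frac{dE}{K\e}.
\]
Then $\int\|\psi_E\|^2d\nu=\|\psi^\e\|^2$. By Plancherel's theorem in $E$,
\[
\int F_\e(\psi_E)\,d\nu(E)=\int|\hat h(u)|^2\,F_\e\big(e^{iuH_0/(K\e)}\psi^\e\big)\,du .
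\]
We claim that
\begin{equation}\label{window}
\lim_{K\to\infty}\limsup_{\e\to0}\E\Big|F_\e(\psi^\e)-\int F_\e(\psi_E)\,d\nu(E)\Big|^2=0 .
\end{equation}
It is enough to check this along an arbitrary sequence with $\e\to0$ and $K\to\infty$ simultaneously. Fix $u$. For admissible $(\e,k)$ we have $e^{\pm iu(H_0-e(k))/(K\e)}\lto1$. So Proposition \ref{packet} gives
\[
O_\e:=A_\e(t)-e^{-iuH_0/(K\e)}A_\e(t)\,e^{iuH_0/(K\e)}\lto0\quad\mbox{a.s.}
\]
By Lemma \ref{transfer}, $\E\|O_\e\psi^\e\|^2\to0$. Dominated convergence in $u$ proves (\ref{window}).

\medskip\noindent
\emph{Step 2: compactness.}
Now fix $K$ and let $\e$ be small. If $\psi_E\neq0$, then $E=e(k)$, where $k$ lies in a fixed compact subset of $(0,\pi)\setminus\{\pi/2\}$. Moreover $\hat\psi_E$ is supported within distance $CK\e$ of $\pm k$. By the Leibniz rule,
\[
\int\|x_\e\psi_E\|^2d\nu\le2L^2+8K^{-2}\|h'\|_2^2\|\psi^\e\|^2\le C .
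\]
Call $E$ \emph{good} if $\psi_E\ne0$ and $\|x_\e\psi_E\|\le M\|\psi_E\|$. The other energies have measure at most $C/M^2$ with respect to $\|\psi_E\|^2d\nu$. For good $E$, the vector $I_{\e,k}\psi_E/\|\psi_E\|$ lies in the compact set
\[
\{f\in\cH\;|\;\|f\|=1,\ \|xf\|\le M,\ \supp\hat f\subset[-CK,CK]\}.
\]
We decompose $\phi^\e$ in the same way into pieces $\phi_{E'}$, with $E'=e(k')$.

\medskip\noindent
\emph{Step 3: distant windows.}
Let $c_\e(E,E')$ be the covariance of $F_\e(\psi_E/\|\psi_E\|)$ and $F_\e(\phi_{E'}/\|\phi_{E'}\|)$. Then $|c_\e|\le\|b\|_\infty^2$. We claim that
\begin{equation}\label{far}
\lim_{K'\to\infty}\limsup_{\e\to0}\ \sup\big\{|c_\e(E,E')|\;\big|\;E,E'\mbox{ good},\ d(k,k')\ge K'\e\big\}=0 .
\end{equation}
If not, Step 2 provides admissible sequences $(\e,k)$ and $(\e,k')$ with $d(k,k')/\e\to\infty$, along which
\[
\psi_E/\|\psi_E\|\lto f,\qquad \phi_{E'}/\|\phi_{E'}\|\lto f',
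\]
and $|c_\e|$ stays away from zero. By Lemma \ref{prufer} and Proposition \ref{packet}, $c_\e$ converges to the covariance of $\langle f,\cA(t)f\rangle$ and $\langle f',\cA'(t)f'\rangle$. Here $\cA$ is driven by $(B,Z)$ and $\cA'$ by $(B,Z')$. Given $B$, these two variables are independent. Their conditional means do not depend on $B$, by Proposition \ref{dirac}. So the covariance is zero, and (\ref{far}) follows.

\medskip
We now integrate $c_\e(E,E')$ against $\|\psi_E\|^2\|\phi_{E'}\|^2\,d\nu(E)\,d\nu(E')$. The pairs with $d(k,k')<K'\e$ have measure at most
\[
\iint_{d(q,q')\le(K'+2CK)\e}|\hat\psi^\e(q)|^2|\hat\phi^\e(q')|^2\,dq\,dq',
\]
whose upper limit is at most $\Delta(\psi,\phi)$. We let $\e\to0$, $K'\to\infty$, $M\to\infty$ and $K\to\infty$, in this order. Then (\ref{window}) and (\ref{far}) give the conclusion.
\end{proof}

\subsection{Proof of Theorem \ref{sample}}

\emph{Sufficiency.}
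For each $k$, the set $\{k'\,|\,d(k,k')\le K\e\}$ consists of at most four intervals of length $2K\e$. So (B) implies $\Delta(\psi,\psi)=0$, and $\Var F_\e(\psi^\e)\to0$ by Proposition \ref{cov}. Integrating over $\theta$ and approximating $a$ as before, we get $\Var W_t^\e(a,b)\to0$. Together with Theorem \ref{mean} this proves the convergence.

\medskip\noindent
\emph{Necessity.}
Suppose that the convergence holds for all $a,b$, but that (B) fails. By Theorem \ref{mean} with $b=1$,
\[
\lim_{L\to\infty}\limsup_{\e\to 0}\E\|1_{|x_\e|>L}\psi_t^\e\|^2=0 .
\]
Hence $\Var F_\e(\psi^\e)\to0$ for all $\theta$ and $b$.

Since (B) fails, along a subsequence there are $k=k_\e\in[0,\pi]$, converging to some $k_*$, such that $|\hat\psi^\e|^2$ has mass at least $c>0$ within distance $\e$ of $\pm k$. By tameness $k_*\notin\Sigma$, so $(\e,k)$ is admissible. By (\ref{tame}) and Rellich's theorem we may also assume that $I\psi^\e\to f$ weakly in $\cH$, and that the Fourier transforms converge in $L^2_{\rm loc}$. In particular $f\ne0$.

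Set $\xi^\e:=\psi^\e-I^*f$. This family is tame and $I\xi^\e\to0$ weakly. For every $K$, the mass of $|\hat\xi^\e|^2$ within distance $K\e$ of $\pm k$ tends to zero.

Take $b$ supported near $\{\pm k_*\}$. Let $\chi\in C(\T)$ be real and even, equal to $1$ on $\supp b$, and equal to $0$ near $\pm(\pi-k_*)$. By Proposition \ref{packet} and the weak convergence,
\[
\langle\xi^\e,A_\e(t)I^*f\rangle\to0,\qquad \langle\xi^\e,A_\e(t)^*I^*f\rangle\to0
\]
in $L^2(\PP)$. Along every admissible sequence, Proposition \ref{packet} also gives $A_\e(t)(1-\chi(p))\lto0$ and $A_\e(t)^*(1-\chi(p))\lto0$. Applying Lemma \ref{transfer} to these two operators, we conclude that
\[
F_\e(\psi^\e)=F_\e(I^*f)+F_\e(\chi(p)\xi^\e)+o(1)\quad\mbox{in }L^2(\PP).
\]
The momentum of $I^*f$ is concentrated within $O(\e)$ of $\pm k$. The vector $\chi(p)\xi^\e$ has vanishing mass within $O(\e)$ of $\pm k$ and of $\pm(\pi-k)$. Thus $\Delta(I^*f,\chi(p)\xi)=0$, and Proposition \ref{cov} yields
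\[
0=\lim\Var F_\e(\psi^\e)\ge\lim\Var F_\e(I^*f)=\Var\langle f,\cA(t)f\rangle .
\]

So $\langle f,\cA(t)f\rangle$ is a.s.\ constant, for all $\theta$ and all values of $b(\pm k_*)$. By Lemma \ref{sa} it is a continuous function of $\Phi$. By (F3) the constant is its value at $\Phi\equiv1$, which is given by free motion. On the other hand, the constant is the mean computed in Proposition \ref{dirac}.

We compare these two values. After rescaling $x$ and $t$ we may take $v=1$. Put
\[
g_\pm(\theta):=\int e^{i\theta y}|f_\pm(y)|^2dy,\quad
\alpha(\theta):=\E[e^{i\theta X_t};S_t=1],\quad \beta(\theta):=\E[e^{i\theta X_t};S_t=-1].
\]
Taking $(b(k_*),b(-k_*))=(1,0)$ and $(0,1)$, we obtain
\[
(\alpha-e^{i\theta t})\,g_++\bar\beta\,g_-=0,\qquad \beta\,g_++(\bar\alpha-e^{-i\theta t})\,g_-=0 .
\]
Since $f\neq0$, we have $(g_+,g_-)\ne0$ for $\theta$ near $0$. So the determinant $|\alpha-e^{i\theta t}|^2-|\beta|^2$ vanishes near $0$. It is real analytic because $|X_t|\le t$, and hence it vanishes for all $\theta$.

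With probability $e^{-t}$ there is no reversal before time $t$. On the complementary event $X_t$ has a density. By the Riemann--Lebesgue lemma the determinant tends to $(1-e^{-t})^2>0$ as $\theta\to\infty$. This is a contradiction. \qed

\section{The limit process}

\begin{proof}[Proof of Theorem \ref{process}]
(1) We compare with the process of constant intensity $1$. For both processes, four or more reversals before time $t$ have probability $O(t^4)$. Hence $\E S_t=1-2p_1-2p_3+O(t^4)$, where $p_m$ is the probability of exactly $m$ reversals. The two intensities agree up to the second reversal, so $p_1$ is the same for both.

Suppose that at time $u$ there have been exactly two reversals, at $t_1<t_2$. Then $X_u=2t_1-2t_2+u$, and the intensity is $1+2\cdot1\{0<X_u<t_1\}$. The condition $0<X_u<t_1$ is equivalent to $u-t_2<t_2-t_1<u/2$. It defines a set of $(t_1,t_2)$ of area $u^2/8$. So $p_3$ exceeds its value for constant intensity by
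\[
\int_0^t2\cdot\frac{u^2}{8}\,du+O(t^4)=\frac{t^3}{12}+O(t^4).
\]
This proves (1).

(2) Let $s=1/T$ and $q(u):=u/(1+u)$. We have $n\,q^{n-1}(1-q)^2=(q^n)'$. Integration by parts therefore shows that $\int_0^\infty2se^{-2su}q(u)^n\,du$ is a bounded stationary solution of (\ref{ber}) with $j=0$, equal to $1$ at $n=0$. As in the proof of Lemma \ref{G2}, it equals $r_n$. Hence
\[
\|r'\|_2^2\le\|r\|_2^2\le\sum_nr_n=\int_0^\infty2se^{-2su}(1+u)\,du=1+\frac1{2s}.
\]
The matrix $\cL_1$ is symmetric. For a real, finitely supported $f$,
\[
\|f\|_2^2=\sum_n(n+1)(f_n^2-f_{n+1}^2)\le2\|f\|_2\Big(\sum_n(n+1)^2(f_{n+1}-f_n)^2\Big)^{1/2}.
\]
The last sum equals $-(f,\cL_1f)$, so $-(f,\cL_1f)\ge\|f\|_2^2/4$. We kill the chain on leaving $\{0,\dots,K\}$ and let $K\to\infty$. This gives $\|P_x\|_{\ell^2\to\ell^2}\le e^{-x/4}$. By (\ref{rho}),
\[
s\big(\varrho_+(x)+\varrho_-(x)\big)\le(2s+1)\,e^{-|x|/4},
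\]
and the claim follows from Proposition \ref{RK}.
\end{proof}

\section{Appendix}

We first list the standard facts used above.

\medskip\noindent
{\bf (F1)} \cite[Theorem 5.4]{KP} Let $\cN^\e$ be matrix valued martingales whose expected quadratic variations are bounded uniformly in $\e$ on compact intervals. Suppose that they converge in law to a Brownian motion $\cN$. Then the solutions of $d\Phi^\e=d\cN^\e\,\Phi^\e(x-)$, $\Phi^\e(0)=1$, converge in law, jointly with $\cN^\e$, to the solution of the It\^o equation $d\Phi=d\cN\,\Phi$.

\medskip\noindent
{\bf (F2)} \cite[Chapter 4]{K} The flow of a linear Stratonovich equation, run in the decreasing direction, solves the same equation with backward Stratonovich integrals.

\medskip\noindent
{\bf (F3)} \cite{SV} Consider the law of the solution of a linear Stratonovich equation, in the topology of locally uniform convergence. Its support contains the solutions obtained by replacing the Brownian motions with smooth paths. In particular $\Phi\equiv1$ is in the support for (\ref{SDE}).

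\medskip\noindent
{\bf (F4)} The generator $\cL_j$ maps the function $n+1$ to at most $2(n+1)$, so $N^{(j)}$ does not explode. If $m$ solves (\ref{ber}) and is bounded on $\{0,1,\dots\}\times[0,\xi]$, then
\[
m_n(\xi)=\E_n\Big[\exp\Big(-s\int_0^\xi(2N_u^{(j)}+j)\,du\Big)\,m_{N^{(j)}_\xi}(0)\Big].
\]
To see this, apply Dynkin's formula up to the hitting time of a level $K$ and let $K\to\infty$.

\medskip\noindent
{\bf (F5)} Let ${\rm Im}\,z>0$. By (\ref{flux}), the $z$-solutions with $u_-(L)=0$ and $u_+(0)=1$ satisfy $|u_-(0)|<1$ and have uniformly bounded norm in $L^2(0,L)$. A limit point as $L\to\infty$ is square integrable at $+\infty$. By (\ref{flux}) again, every nonzero solution which is square integrable at $+\infty$ has $|u_+|>|u_-|$ everywhere. Such a solution is therefore unique up to a factor. The line spanned by $u(y)$ depends only on the increments of the noise to the right of $y$. The same holds at $-\infty$ with $+$ and $-$ exchanged.

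\medskip
The last lemma is an instance of the last exit argument for Eulerian trails \cite{AB}. We use the notation of the proof of Proposition \ref{RK}.

\begin{lemma}\label{lastexit}
Fix a profile with end point $x$ and final direction $\tau$. The map from a path to the numbers $(j(z))_z$ is a bijection from the paths with this profile onto $\prod_z\{1,\dots,c(z)\}$.
\end{lemma}

\begin{proof}
Let $z$ be a turning point of type $\kappa$. The number of arrivals at $z$ in direction $\kappa$ is $c(z)$ if $\kappa(z-x)>0$, and $c(z)+1$ otherwise. In the second case the path must pass through $z$ in direction $\kappa$ after turning there, in order to reach $x$. So $j(z)\le c(z)$ in both cases. The profile and the numbers $j(z)$ clearly determine the path.

Conversely, let $1\le j(z)\le c(z)$ be given. The \emph{marked points} are $0$, $x$ and the turning points. A \emph{gate} is a pair $(y,\kappa)$, where $y$ is a marked point and $\kappa$ is a direction of arrival. The profile prescribes a number of entries for each gate. We number these entries and attach an \emph{exit} to each of them:
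\begin{itemize}
\item the $j(z)$-th entry of $(z,\kappa)$, where $z$ is a turning point of type $\kappa$, is followed by a reversal;
\item the last entry of $(x,\tau)$ is followed by stopping;
\item every other entry is followed by going straight on.
\end{itemize}
By (i)--(iii), the number of exits leading to any gate equals its prescribed number of entries, provided that we count the initial step from $0$ as an exit. So a particle that follows these instructions never exceeds the prescribed numbers. It must therefore stop, and it does so after using all the entries of $(x,\tau)$.

Suppose that some gate has an unused entry. Then its last exit is unused, so the gate to which this exit leads also has an unused entry. Repeating this, we find a cycle of last exits which avoids $(x,\tau)$.

The rightmost point $z$ of the cycle is a turning point of type $+$ whose last entry is followed by a reversal. Since $j(z)\le c(z)$, this forces $z>x$. In the same way the leftmost point of the cycle lies to the left of $x$. Hence the cycle passes through $x$ in both directions and contains $(x,\tau)$, a contradiction. So all entries are used, and the path has the given profile.
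\end{proof}

\end{document}
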